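\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\def\<{\langle}
\def\>{\rangle}
\def\d{{\rm d}}
\def\div{{\rm div}\,}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cA{\mathcal{A}}
\def\cM{\mathcal{M}}
\def\cK{\mathcal{K}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\FC{\mathcal{FC}}
\def\one{{\bf 1}}
\def\eps{\varepsilon}

\begin{document}

\title{The Zimm equation without preaveraging: a non-Gaussian scaling limit and the $t^{2/3}$ law}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The continuum Zimm equation describes an ideal polymer carried by a thermally fluctuating Stokes fluid in $\R^3$. We keep the full dependence of the Oseen tensor on the configuration and prove that the equilibrium dynamics has a scaling limit with dynamic exponent $3$, with no small parameter and no logarithmic correction. The limit is self-similar, mixing and not Gaussian. A tagged monomer has mean square displacement asymptotic to $c\,t^{2/3}$, where $c$ is positive and strictly smaller than the constant predicted by preaveraging. The main step is a Poincar\'e inequality on Wiener space in which the path is deformed only by incompressible flows of the ambient space.
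\end{abstract}

\section{Introduction}

Let $X(t,s)\in\R^3$ be the position at time $t$ of the monomer with label $s\in\R$ of an infinite Gaussian chain in a viscous solvent. When temperature, viscosity and spring constant equal one, the Zimm equation \cite{KR,Zimm,DE} is, formally,
\begin{equation}\label{zimm}
\aligned
\d X(t,s)=&\ \Big[\kappa\,\partial_s^2X(t,s)+\int_\R O\big(X(t,s)-X(t,s')\big)\,\partial_{s'}^2X(t,s')\,\d s'\Big]\d t\\
&+\sqrt{2\kappa}\,\d W(t,s)+\sqrt2\,\mathcal U(\d t,X(t,s)).
\endaligned
\end{equation}
Here $\kappa>0$ is the inverse friction coefficient, $W$ is a cylindrical Wiener process, and
$$O(x)=\frac1{8\pi|x|}\Big({\rm Id}+\frac{x\otimes x}{|x|^2}\Big)$$
is the Oseen tensor. The transport noise $\mathcal U$ is independent of $W$, white in time, and has covariance $O(x-y)$. In equilibrium, $s\mapsto X(t,s)$ is a two-sided Brownian motion. Without the two hydrodynamic terms, \eqref{zimm} is the Rouse model, that is, the random string of \cite{Funaki}.

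The classical theory replaces $O(X(t,s)-X(t,s'))$ by its equilibrium mean. This step, called preaveraging, makes the equation linear. It led Zimm \cite{Zimm} to the relaxation time $L^{3/2}$ for a chain of length $L$, and Dubois-Violette and de Gennes \cite{DVG} to the law
\begin{equation}\label{pre}
\E|X(t,0)-X(0,0)|^2\sim c_{\rm pre}\,t^{2/3},\qquad c_{\rm pre}=\frac{6\,\Gamma(1/3)}{\pi\,(3\pi)^{2/3}}.
\end{equation}
In three dimensions the fluctuations of the Oseen tensor are as large as its mean on every scale, so the approximation is uncontrolled. Renormalization group expansions around the upper critical dimension predict that the full equation is governed by a nontrivial fixed point with the same exponent \cite{OK,Wiese}. Simulations support this picture \cite{AD,LD}; see \cite{Prakash} for a survey. Variational bounds on transport coefficients go back to Rotne and Prager \cite{RP} and Fixman \cite{Fixman}, and Mattingly, McKinley and Pillai \cite{MMP} proved ergodicity for two beads in a stochastic Stokes flow. As far as we know, the predicted fixed point has not been constructed. We construct it here and prove convergence to it.

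We interpret \eqref{zimm} through its Dirichlet form, as is usual for reversible equations; \cite{GOS} is a recent example in fluctuating hydrodynamics. Let $B$ be a two-sided Brownian motion in $\R^3$ with $B_0=0$, let $\mu$ be its law, and let $\<\cdot,\cdot\>$ be the pairing of $L^2(\R;\R^3)$. Let $\cT$ be the space of compactly supported $\phi\in L^2(\R;\R^3)$ with zero integral, and put $\ell_\phi=\<B,\phi\>$. The class $\FC$ consists of the functions $F=\Phi(\ell_{\phi_1},\dots,\ell_{\phi_n})$, where $\phi_a\in\cT$ and $\Phi$ is smooth, with derivatives of all orders growing at most exponentially. Set $DF=\sum_a\partial_a\Phi\,\phi_a$ and
\begin{equation}\label{form}
\aligned
\cM(f)&=\iint f(s)\cdot O(B_s-B_{s'})f(s')\,\d s\,\d s',\\
\cE_\kappa(F)&=\E\big[\cM(DF)+\kappa\|DF\|_{L^2}^2\big].
\endaligned
\end{equation}
This is the form of the \emph{shape} $X(t,\cdot)-X(t,0)$. The position of the chain is determined by the shape process, because the centre of mass of a long piece has vanishing mobility. We write $(h)_I$ for the mean of $h$ over an interval $I$.

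\begin{theorem}[Existence]\label{thm-existence}
For $\kappa>0$ the form $(\cE_\kappa,\FC)$ is closable in $L^2(\mu)$. There is a continuous random field $X^\kappa$ on $[0,\infty)\times\R$, unique in law, such that $X^\kappa(0,0)=0$, the shape is the stationary Markov process associated with the closure of $\cE_\kappa$, and $(X^\kappa(t,\cdot)-X^\kappa(0,\cdot))_I\to0$ in $L^2$ as $|I|\to\infty$, for each $t$.
\end{theorem}

We call $X^\kappa$ the equilibrium solution of \eqref{zimm}. Its shape is the limit of the Galerkin approximations of Section \ref{sec-existence}. Our main theorem describes it on large scales.

\begin{theorem}[Scaling limit]\label{thm-limit}
There is a continuous random field $Z$ such that, for every $\kappa>0$,
$$\eps X^\kappa(\eps^{-3}t,\eps^{-2}s)\longrightarrow Z(t,s)\qquad\mbox{as }\eps\to0,$$
in law in $C([0,\infty)\times\R;\R^3)$. Moreover:
\begin{itemize}
\item[\rm(i)] The law of $Z$ is invariant under this rescaling. Its shape is a stationary, reversible and mixing Markov process with marginal $\mu$.
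\item[\rm(ii)] For every $t>0$, the pair $(Z(0,\cdot),Z(t,\cdot))$ is not Gaussian.
\item[\rm(iii)] With $c_Z=\E|Z(1,0)|^2$, we have
$$\lim_{t\to\infty}t^{-2/3}\,\E|X^\kappa(t,0)|^2=c_Z,\qquad 0<c_Z<c_{\rm pre}.$$
\end{itemize}
\end{theorem}

Thus preaveraging gives the correct exponent in \eqref{pre}, but the wrong constant and the wrong limit process. Corollary \ref{cor-finite} gives the corresponding limit for finite chains. All our statements concern the continuum equation in equilibrium. We do not treat discrete bead-spring chains, and we do not claim a spectral gap.

Rescaling replaces $\kappa$ by $\eps\kappa$, and the forms decrease as $\eps\to0$. The difficulty is that a decreasing limit of closed forms can degenerate: the limiting chain might be frozen or rigid. A heuristic count shows that this is a real possibility. The path $B$ has double points \cite{DEK}, and two strands come within distance $r$ of each other at about $1/r$ places. Shearing the fluid across one such gap dissipates about $r$. Hence each dyadic scale contributes equally to the friction of a generic deformation, and the total diverges logarithmically. The next inequality shows that this divergence does not slow the chain down. Let $\mathcal G_I$ be the $\sigma$-algebra generated by the increments of $B$ in $I$.

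\begin{theorem}[Poincar\'e inequality]\label{thm-poincare}
There is $C<\infty$ such that, for all $I=[a,b]$ and $F\in\FC$,
\begin{equation}\label{poincare}
\E\big|\E[F\,|\,\mathcal G_I]-\E[F\,|\,B_b-B_a]\big|\le C|I|^{3/4}\,\cE_0(F)^{1/2}.
\end{equation}
\end{theorem}

To prove it, we modify a given deformation by infinitesimal rotations of small Brownian bridges. These preserve $\mu$, like the tangent processes of \cite{CM}, so they do not change the mean derivative of $F$. We choose them, scale after scale, to reduce the relative velocity at the double points by a fixed factor. The corrected deformation is then extended to $\R^3$ by a construction of Whitney type, as in \cite{JW}. Incompressibility is handled by showing that a Brownian path is very unlikely to form a fine net, which controls the pressure.

Section \ref{sec-existence} contains the construction of the processes. In Section \ref{sec-limit} we deduce Theorem \ref{thm-limit} from Theorem \ref{thm-poincare}, which is proved in Section \ref{sec-poincare}. Two geometric lemmas are proved in the appendix. Throughout, $c$ and $C$ are positive constants that may change from line to line.

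\section{Equilibrium solutions of \eqref{zimm}}\label{sec-existence}

Here we construct $X^\kappa$ for all $\kappa\ge0$, with bounds that are uniform as $\kappa\to0$.

\subsection{Preliminaries}

For $s\in I$, put $a_I(s)=\int_I|B_s-B_{s'}|^{-1}\d s'$. Since $|B_u|-\int_0^u|B_{s}|^{-1}\d s$ is a Brownian motion, $\|a_I(s)\|_{L^q}\le C_q|I|^{1/2}$ for all $q<\infty$. If $f\in L^2$ is supported in $I$, then
$$\iint\frac{|f(s)|\,|f(s')|}{|B_s-B_{s'}|}\,\d s\,\d s'\le\int|f(s)|^2a_I(s)\,\d s.$$
For deterministic $f$, Minkowski's inequality therefore gives
\begin{equation}\label{M-bound}
\|\cM(f)\|_{L^q}\le C_q|I|^{1/2}\|f\|_{L^2}^2.
\end{equation}
Also, for $F\in\FC$, the vector measure ${\bf f}=\int DF(s)\,\delta_{B_s}\d s$ has finite Newtonian energy almost surely. The Stokes system $-\Delta U+\nabla\mathsf p={\bf f}$, $\div U=0$ thus has a solution with $\nabla U,\mathsf p\in L^2(\R^3)$. It satisfies $\cM(DF)=\|\nabla U\|_{L^2}^2$ and
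\begin{equation}\label{stokes}
\<DF,u(B)\>=\int_{\R^3}\big(\nabla U:\nabla u-\mathsf p\,\div u\big),\qquad u\in C_c^\infty(\R^3;\R^3).
\end{equation}

\begin{lemma}\label{lem-closable}
The form $(\cE_\kappa,\FC)$ is closable if $\kappa>0$.
\end{lemma}

\begin{proof}
Let $F_n\to0$ in $L^2(\mu)$ be Cauchy for $\cE_\kappa$. Gaussian integration by parts along smooth compactly supported shifts shows that $D$ is closable. Hence $DF_n\to0$ in $L^2(\mu\otimes\d s)$, and almost surely in $L^2(\d s)$ along a subsequence. By \eqref{stokes}, $\cM(DF)$ is the supremum of $\<DF,u(B)\>^2$ over divergence free $u\in C_c^\infty$ with $\|\nabla u\|_{L^2}\le1$. By transience, $u(B)\in L^2(\d s)$. So along the subsequence $\cM(DF_m)\le\liminf_n\cM(DF_m-DF_n)$, and Fatou's lemma gives $\cE_\kappa(F_m)\to0$.
\end{proof}

For $\kappa\ge0$, let $\bar\cE_\kappa$ be the lower semicontinuous envelope in $L^2(\mu)$ of $\cE_\kappa$, extended by $+\infty$ outside $\FC$. This is the largest closed form below $\cE_\kappa$ \cite{Simon}, and for $\kappa>0$ it is the closure. Denote its semigroup by $T^\kappa_t$. The resolvent $\mathsf R_\kappa=\int_0^\infty e^{-t}T_t^\kappa\,\d t$ satisfies
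\begin{equation}\label{resolvent}
\E[g\,\mathsf R_\kappa g]=\sup_{F\in\FC}\big\{2\E[gF]-\E F^2-\cE_\kappa(F)\big\}.
\end{equation}

\subsection{Finite-dimensional approximation and moment bounds}

Let $\cT_n\subset\cT$ consist of the step functions on the grid $2^{-n}\Z$ with support in $[-n,n]$, and let $\FC_n$ be the corresponding cylinder functions. By \eqref{M-bound}, $\bigcup_n\FC_n$ is dense in $\FC$ for the form norm.

Fix a basis $(\phi_a)$ of $\cT_n$ and put $y=(\ell_{\phi_a})_a$. Given $y$, each coordinate of $B_s-B_{s'}$ has variance at least $c_n|s-s'|$ for $s,s'\in[-n,n]$. Indeed, this variance is the squared $L^2$ distance from $\one_{[s,s']}$ to a finite-dimensional space of continuous functions. It follows that
$$\cE_\kappa(\Phi(y))=\E[\nabla\Phi\cdot a(y)\nabla\Phi]$$
with a bounded matrix $a$, which is uniformly elliptic when $\kappa>0$. In that case the form defines a stationary reversible diffusion, the Galerkin approximation. We extend its semigroup $T_t^{\kappa,n}$ to $L^2(\mu)$ by first conditioning on $y$.

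\begin{lemma}\label{lem-semigroup}
For $t>0$, we have $T_t^{\kappa,n}\to T_t^\kappa$ as $n\to\infty$ if $\kappa>0$, and $T^\kappa_t\to T_t^0$ as $\kappa\to0$. Both limits are strong in $L^2(\mu)$.
\end{lemma}

\begin{proof}
This is the monotone convergence argument of \cite{Simon}. The Galerkin resolvents are given by \eqref{resolvent} with $\FC_n$ in place of $\FC$. In both limits the suprema increase to the required one, so the resolvents converge strongly. The semigroups are obtained from the resolvents by applying $x\mapsto e^{t-t/x}$, which extends continuously to $[0,1]$.
\end{proof}

In particular $T_t^\kappa$ is a symmetric Markov semigroup for every $\kappa\ge0$. Let $Y^\kappa$ be the associated stationary process. By Lemma \ref{lem-semigroup}, the finite-dimensional distributions converge in both limits.

\begin{lemma}\label{lem-ito}
If $\kappa\ge0$, $q\ge2$ and $\phi\in\cT$ is supported in $I$, then
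$$\|\<Y^\kappa_t-Y^\kappa_0,\phi\>\|_{L^q}\le C_q\,t^{1/2}\big(|I|^{1/2}+\kappa\big)^{1/2}\|\phi\|_{L^2}.$$
\end{lemma}

\begin{proof}
We use the Lyons--Zheng decomposition \cite[Section 5.7]{FOT}, in the manner of the It\^o trick of \cite{GJ}. For the Galerkin diffusion and $\phi\in\cT_n$, the increment of $\ell_\phi$ is half the difference of a forward and a backward martingale increment. Their brackets have density $2\E[\cM(\phi)\,|\,y]+2\kappa\|\phi\|_{L^2}^2$. The bound follows from the Burkholder--Davis--Gundy inequality, stationarity and \eqref{M-bound}. By Fatou's lemma it survives the limits $n\to\infty$ and $\kappa\to0$, and it extends to $\cT$ by approximation.
\end{proof}

Put $\Delta_I(t)=(Y^\kappa_t-Y^\kappa_0)_I$. Let $|I|\le|I'|$, and join each of these intervals to a common larger one through nested intervals of geometrically growing length. Summing the bounds of Lemma \ref{lem-ito}, we get
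\begin{equation}\label{cauchy}
\|\Delta_I(t)-\Delta_{I'}(t)\|_{L^q}\le C_q\,t^{1/2}\big(|I|^{-1/4}+\kappa^{1/2}|I|^{-1/2}\big).
\end{equation}
So $\Delta(t)=\lim_{|I|\to\infty}\Delta_I(t)$ exists in $L^q$. For $\kappa\ge0$ we define
$$X^\kappa(t,s)=Y^\kappa_t(s)-\Delta(t).$$

\begin{proposition}\label{prop-tight}
The fields $X^\kappa$ have continuous versions, and $X^\kappa\to X^0$ in law in $C([0,\infty)\times\R;\R^3)$ as $\kappa\to0$.
\end{proposition}

\begin{proof}
The increments in $s$ are Brownian. In particular $\|Y^\kappa_t(s)-(Y^\kappa_t)_I\|_{L^q}\le C_q|I|^{1/2}$ for $s\in I$. Combine this with \eqref{cauchy} and stationarity, taking $|I|=\tau^{2/3}+(\kappa\tau)^{1/2}$. The result is
\begin{equation}\label{holder}
\|X^\kappa(t+\tau,s)-X^\kappa(t,s)\|_{L^q}\le C_q\big(\tau^{1/3}+(\kappa\tau)^{1/4}\big).
\end{equation}
Kolmogorov's criterion gives continuity, and tightness for $\kappa\le1$. The finite-dimensional distributions converge because those of $Y^\kappa$ do and \eqref{cauchy} is uniform for $\kappa\le1$.
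\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-existence}]
Closability is Lemma \ref{lem-closable}, and the field just constructed has the required properties. Conversely, these properties force $X^\kappa(t,0)=-\Delta(t)$, which gives uniqueness.
\end{proof}

\section{The scaling limit}\label{sec-limit}

In this section we assume the results of Section \ref{sec-poincare}. The map $S_\eps B=\eps B_{\eps^{-2}\cdot}$ preserves $\mu$, and $D(F\circ S_\eps)(s)=\eps^3(DF\circ S_\eps)(\eps^2s)$. Since $O$ is homogeneous of degree $-1$,
\begin{equation}\label{scaling}
\cE_\kappa(F\circ S_\eps)=\eps^3\cE_{\eps\kappa}(F).
\end{equation}
Hence $\eps X^\kappa(\eps^{-3}\cdot,\eps^{-2}\cdot)$ has the law of $X^{\eps\kappa}$. The forms are also invariant under rotations of $\R^3$ and shifts of the label.

We shall use twice that a stretched chain has small mobility. Fix a smooth $h\ge0$ supported in $[0,2]$, strictly increasing on $[0,1]$ and strictly decreasing on $[1,2]$. For $b>0$ put
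$$\Xi_b=\exp\big(-b\<B,h''e_1\>-\tfrac12b^2\|h'\|_{L^2}^2\big)\in\FC.$$
By the Cameron--Martin theorem, $\Xi_b\,\mu$ is the law of $B+bhe_1$. Therefore, for almost every $(s,s')\in[0,2]\times\R$,
\begin{equation}\label{stretch}
\E\big[\Xi_b|B_s-B_{s'}|^{-1}\big]\le C|s-s'|^{-1/2},\qquad\lim_{b\to\infty}\E\big[\Xi_b|B_s-B_{s'}|^{-1}\big]=0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-limit}]
Take $Z=X^0$. Convergence and self-similarity follow from \eqref{scaling} and Proposition \ref{prop-tight}. The limit in (iii) then follows from the moment bound \eqref{holder}.

\emph{Mixing.} The left side of \eqref{poincare} is continuous on $L^2(\mu)$, so the inequality holds with $\bar\cE_0$ in place of $\cE_0$. If $\bar\cE_0(F)=0$, then
$$\E[F\,|\,\mathcal G_{[-a,a]}]=\E[F\,|\,B_a-B_{-a}]\qquad\mbox{for all }a>0.$$
As $a\to\infty$, the left side tends to $F$. The right side tends to $\E F$, because the maximal correlation between $B_a-B_{-a}$ and any fixed $\mathcal G_I$ tends to zero. So $F$ is constant, and the spectral theorem gives $T^0_tg\to\E g$ for all $g\in L^2(\mu)$. This proves (i).

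It also gives $c_Z>0$. Otherwise scale and shift invariance would imply $Z(t,s)=Z(0,s)$ for all $t,s$, contradicting mixing.

\emph{Proof of} (ii). If the pair is Gaussian for one $t$, it is Gaussian for all $t$ by scaling. Let $y_t=(\<Y^0_t,\phi_a\>)_a$ for finitely many $\phi_a\in\cT$. By reversibility $y_t-y_0$ is uncorrelated with $y_t+y_0$, hence independent of it. Its covariance is $2tA+o(t)$, where $A_{aa'}=\bar\cE_0(\ell_{\phi_a},\ell_{\phi_{a'}})$. Taylor's formula gives
$$\bar\cE_0(\Phi(y))=\lim_{t\to0}\frac1{2t}\E|\Phi(y_t)-\Phi(y_0)|^2=\E[\nabla\Phi\cdot A\nabla\Phi].$$
Take a nonzero $\phi\in\cT$ supported in $[0,2]$. Apply the inequality $\bar\cE_0\le\cE_0$ to $\Xi_b^{1/2}\cos(\lambda\ell_\phi)$ and $\Xi_b^{1/2}\sin(\lambda\ell_\phi)$. Adding, dividing by $\lambda^2$ and letting $\lambda\to\infty$, we obtain $\bar\cE_0(\ell_\phi)\le\E[\Xi_b\cM(\phi)]$. By \eqref{stretch}, $\bar\cE_0(\ell_\phi)=0$. This contradicts the previous step.

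\emph{Proof that $c_Z<c_{\rm pre}$.} By \eqref{resolvent}, for $g\in L^2(\mu)$ and $F\in\FC$,
$$\frac12\int_0^\infty e^{-t}\,\E|g(Y^0_t)-g(Y^0_0)|^2\,\d t\le\E(g-F)^2+\cE_0(F).$$
Let $\psi$ be a bounded, compactly supported probability density and let $G\in\FC$. Take $g=(B\cdot e_1)_I$ and $F=g-\<B,\psi e_1\>-G$, and let $|I|\to\infty$. By \eqref{M-bound}, \eqref{cauchy} and isotropy,
\begin{equation}\label{trial}
\tfrac16\Gamma(\tfrac53)\,c_Z\le H(\psi,G):=\E\big(\<B,\psi e_1\>+G\big)^2+\E\cM(\psi e_1+DG).
\end{equation}
We have $\E O(B_s)=\frac1{6\pi}(\frac2{\pi|s|})^{1/2}{\rm Id}$. Truncation therefore extends \eqref{trial} to bounded densities $\psi$ with a finite first moment. With $\gamma(\omega)=|\omega|^{3/2}/(3\pi)$, Plancherel's formula gives
$$H(\psi,0)=\int_\R\frac{|1-\hat\psi|^2+\gamma|\hat\psi|^2}{\omega^2}\,\frac{\d\omega}{2\pi}.$$
Choose $\hat\psi=(1+\gamma)^{-1}$. This $\psi$ is an exponential mixture of symmetric $\frac32$-stable densities. It is positive and bounded, with a finite first moment, and
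$$H(\psi,0)=\int_0^\infty e^{-t}\int_\R\frac{1-e^{-t\gamma}}{\omega^2}\,\frac{\d\omega}{2\pi}\,\d t=\tfrac16\Gamma(\tfrac53)\,c_{\rm pre}.$$
On the other hand,
$$\frac1{2b}\frac{\d}{\d\lambda}\Big|_{\lambda=0}H(\psi,\lambda\Xi_b)=\int\psi h-\iint h''(s)\psi(s')\,\E\big[\Xi_bO_{11}(B_s-B_{s'})\big]\,\d s\,\d s'.$$
By \eqref{stretch} this is positive for large $b$. Hence $H(\psi,\lambda\Xi_b)<H(\psi,0)$ for some $\lambda<0$, and \eqref{trial} gives the claim.
\end{proof}

For a chain of length $L$ with free ends, restrict \eqref{form} to test functions supported in $[0,L]$. Lemmas \ref{lem-closable} and \ref{lem-semigroup} apply unchanged and give a stationary shape process $Y^{\kappa,L}$.

\begin{corollary}\label{cor-finite}
Fix $\kappa>0$ and put $\tilde Y^L_t(s)=L^{-1/2}Y^{\kappa,L}_{L^{3/2}t}(Ls)$ for $s\in[0,1]$. As $L\to\infty$, the finite-dimensional distributions of $\tilde Y^L$ converge to those of a mixing reversible Markov process that does not depend on $\kappa$. For every bounded observable $g$ that is not almost surely constant,
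$$\int_0^\infty{\rm Cov}\big(g(\tilde Y^L_0),g(\tilde Y^L_t)\big)\,\d t$$
increases to a limit in $(0,\infty)$.
\end{corollary}

\begin{proof}
By \eqref{scaling}, $\tilde Y^L$ is the shape process on $[0,1]$ with parameter $\kappa L^{-1/2}$, so it converges. We claim that
\begin{equation}\label{finite-poincare}
\E|F-\E F|\le C\cE_0(F)^{1/2}
\end{equation}
for cylinder functions on $[0,1]$. By scaling we may work on $[0,\frac14]$ instead. In view of \eqref{poincare}, it remains to treat $\Psi(x)=\E[F\,|\,B_{1/4}=x]$. Let $\chi$ be the tent function of height one on $[0,\frac12]$. Since $DF$ is supported in $[0,\frac14]$, we have $\E|\nabla\Psi(B_{1/4})|=\E\<DF,\chi\,{\bf n}\>$ for a unit vector ${\bf n}$ depending on $B_{1/4}$. Proposition \ref{prop-key} and \eqref{pisier} below prove the claim.

Mixing follows as before. By the spectral theorem, the integrated covariance equals $\sup_F\{2\,{\rm Cov}(g,F)-\cE_{\kappa L^{-1/2}}(F)\}$. This is positive, increases with $L$, and is at most $C\|g\|_\infty^2$ by \eqref{finite-poincare}.
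\end{proof}

\section{The Poincar\'e inequality for the Oseen form}\label{sec-poincare}

Put $r_k=2^{-k}$ and $\cF_k=\sigma(B_s:s\in r_k^2\Z)$. A \emph{$k$-interval} is an interval between consecutive points of $r_k^2\Z$. Let $\cA_k$ be the space of bounded, $\cF_k$-measurable random functions $v:\R\to\R^3$ that are continuous, affine on each $k$-interval, and zero outside $[0,1]$. The notation $|v|\le M$ always refers to a deterministic bound. Our goal is the following estimate.

\begin{proposition}\label{prop-key}
If $v\in\cA_k$, $|v|\le1$ and $F\in\FC$, then
$$|\E\<DF,v\>|\le C\,2^{3k/4}\,\cE_0(F)^{1/2}.$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm-poincare}]
By scaling and shift invariance, assume $I=[0,1]$. We use the dimension-free Gaussian inequality \cite{Pisier}
\begin{equation}\label{pisier}
\E|\Psi(\zeta)-\E\Psi(\zeta)|\le C\,\E|\nabla\Psi(\zeta)|,\qquad\zeta\sim N(0,{\rm Id}).
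\end{equation}
Let $F_k$ be the conditional expectation of $F$ given $B$ on $r_k^2\Z\cap[0,1]$. On $[0,1]$, the piecewise linear interpolations of $B$ at levels $k+1$ and $k$ differ by $\sum_a\zeta_ah_a$. Here $\zeta$ is a standard Gaussian vector independent of $\cF_k$. The $h_a\in\cA_{k+1}$ are deterministic, vanish on $r_k^2\Z$, and have orthonormal derivatives.

The derivative $\partial_{\zeta_a}F_{k+1}$ is the conditional expectation of $\<DF,h_a\>$. So \eqref{pisier} gives
$$\E|F_{k+1}-F_k|\le C\,\E|\nabla_\zeta F_{k+1}|=C\,\E\<DF,v\>,\qquad v=\sum_a{\bf n}_ah_a,$$
for an $\cF_{k+1}$-measurable unit vector ${\bf n}$. Since $\|v'\|_{L^2}=1$ and $v$ vanishes on $r_k^2\Z$, we have $|v|\le r_k$. Proposition \ref{prop-key} bounds the right side by $C2^{-k/4}\cE_0(F)^{1/2}$. Now sum over $k\ge0$.
\end{proof}

Since $\cA_k\subset\cA_{k+1}$, we assume from now on that $k$ exceeds a large absolute constant.

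\subsection{The contact energy}

Let $g_a$ be the centred Gaussian density on $\R^3$ with covariance $a\,{\rm Id}$. Given $\cF_k$, the vector $B_s-B_{s'}$ is Gaussian, with mean $m_k$ and covariance $\sigma_k^2\,{\rm Id}$, say. For $\rho\ge0$ define
$$p^\rho_k(s,s')=g_{\sigma_k^2+\rho^2}(m_k),\qquad p_k=p_k^0.$$
For almost every $(s,s')$ this is a martingale in $k$, with mean $g_{|s-s'|+\rho^2}(0)$. Write $\delta v(s,s')=v(s)-v(s')$. The \emph{contact energy} of $v\in\cA_k$ is
$$Q(v)=\E\iint_{\R^2}|\delta v|^2\,p_k\,\d s\,\d s'.$$
It measures the relative velocity at double points, and it is unchanged if $k$ is increased. If $|v|\le1$, then
\begin{equation}\label{Q0}
Q(v)\le C\int_0^1\!\!\int_\R\frac{\min(1,4^k|s-s'|)^2}{|s-s'|^{3/2}}\,\d s'\d s\le C2^k.
\end{equation}

A \emph{cell} is either a square $I\times I'$ formed by two distinct $k$-intervals, or one of the two triangles into which the diagonal cuts $I\times I$. In the second case we put $I'=I$. A cell is \emph{tame} if the values of $B$ at the endpoints of $I$ and $I'$ form a set of diameter at most $kr_k$. The next lemma is proved in the appendix.

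\begin{lemma}\label{lem-cell}
Let $v\in\cA_k$, $|v|\le1$ and $0\le\rho\le k^{-2}r_k$.
\begin{itemize}
\item[\rm(i)] Every cell $\mathcal C$ satisfies $\iint_{\mathcal C}|\delta v|^2p_k\le Cr_k$.
\item[\rm(ii)] If $\mathcal C$ is tame and $S\subset\mathcal C$ is measurable, then
$$\iint_S|\delta v|^2p_k^\rho\le Ck^8\big(|S|/|\mathcal C|\big)^{1/5}\iint_{\mathcal C}|\delta v|^2p_k.$$
\item[\rm(iii)] The cells that are not tame contribute at most $e^{-ck^2}$ to $\E\iint|\delta v|^2p_k^\rho$.
\end{itemize}
\end{lemma}

In particular, if $v\in\cA_k$, $|v|\le M$ and $0<\rho\le k^{-2}r_k$, then
\begin{equation}\label{near}
\E\iint|\delta v|^2g_{\rho^2}(B_s-B_{s'})\,\d s\,\d s'\le Ck^8Q(v)+M^2e^{-ck^2}.
\end{equation}

\subsection{Lowering the contact energy by rotations}

The following lemma removes the logarithmic divergence described in the introduction. Put $k^+=k+\lceil k^{1/10}\rceil+1$.

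\begin{lemma}\label{lem-gain}
There is $c_1\in(0,1)$ with the following property. For $v\in\cA_k$ with $|v|\le M$, there exists $w\in\cA_{k^+}$ with $|w|\le M$ such that $\E\<DF,w\>=0$ for all $F\in\FC$, and
$$Q(v+w)\le(1-c_1)Q(v)+M^2e^{-ck^2},\qquad\E\|w\|_{L^2}^2\le r_kQ(v).$$
\end{lemma}

\begin{proof}
We may take $M=1$. Put $n=\lceil k^{1/10}\rceil$, $l=k+n$, $r=r_l$ and $\theta=2^{-n/10}$. Note that $\theta$ is smaller than any fixed negative power of $k$.

\emph{Step 1: the corrector.} Let $J\subset[0,1]$ be an $l$-interval and let $\varphi_J$ be the tent function of height one on $J$. Let $r\xi_J$ be the value of $B$ at the midpoint of $J$ minus the mean of its values at the endpoints. We look for $w$ of the form
$$w=\sum_J\Omega_J\times\eta_J,\qquad\eta_J=\varphi_J\,\xi_J\one_{\{|\xi_J|\le1\}},$$
with bounded $\cF_l$-measurable vectors $\Omega_J$. The Gaussian vector $\xi_J$ is isotropic and independent of $B-r\varphi_J\xi_J$, and the latter determines $\cF_l$. Rotation invariance thus gives
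$$\E\<DF,\Omega_J\times\eta_J\>=r^{-1}\E\big[\one_{\{|\xi_J|\le1\}}(\Omega_J\times\xi_J)\cdot\nabla_{\xi_J}F\big]=0.$$
Define
$$G_J=\E\Big[\iint(\delta\eta_J\times\delta v)\,p_{l+1}\,\Big|\,\cF_l\Big],\qquad A_J=r+\iint|\delta\varphi_J|\,p_l.$$
Then $\E A_J<\infty$ and $|G_J|\le2A_J$. At most two of the $\delta\eta_J$ are nonzero at any point, and $|\delta\eta_J|^2\le|\delta\varphi_J|$. Hence
$$Q(v+w)\le Q(v)+2\,\E\sum_J\big(\Omega_J\cdot G_J+A_J|\Omega_J|^2\big).$$
Choose $\Omega_J=-G_J/(2A_J)$. Then $|w|\le1$ and
\begin{equation}\label{descent}
Q(v+w)\le Q(v)-\tfrac12\Sigma,\qquad\Sigma:=\E\sum_J\frac{|G_J|^2}{A_J}.
\end{equation}
In particular $\Sigma\le2Q(v)$. Since $A_J\ge r$, also $\E\|w\|_{L^2}^2\le r\Sigma/4\le r_kQ(v)$. It remains to prove that $\Sigma\ge cQ(v)-e^{-ck^2}$.

\emph{Step 2: regular pairs.} For a $k$-interval $I\subset[0,1]$, let
$$\nu_I=r_k^{-2}\,\E\Big[\int_\R\exp\Big(-\frac{|B_u-B_{\inf I}|}{kr_k}\Big)\d u\,\Big|\,\cF_k\Big].$$
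Scaling, Khasminskii's lemma and Jensen's inequality give $\E\exp(c\nu_I/k^2)\le C$. Each interval that forms a tame cell with $I$ contributes at least $c$ to $\nu_I$. By Lemma \ref{lem-cell}(i), the tame cells in $I\times\R$, over all $I\subset[0,1]$ with $\nu_I>k^4$, therefore contribute at most $e^{-ck^2}$ to $Q(v)$.

Call $(s,s')$ \emph{regular} if the following hold:
\begin{itemize}
\item it lies in a tame cell $\mathcal C\subset I\times I'$ with $I\subset[0,1]$ and $\nu_I\le k^4$;
\item $s$ and $s'$ are at distance at least $\theta r_k^2$ from each other and from $r_k^2\Z$;
\item $|\delta v(s,s')|\ge\theta\max_{\mathcal C}|\delta v|$.
\end{itemize}
The set $\mathcal P$ of regular pairs is $\cF_k$-measurable. By symmetry, pairs with $s\in[0,1]$ carry at least half of $Q(v)$. Since $\delta v$ is affine on each cell, the last two conditions remove at most a fraction $C\theta$ of its area. Lemma \ref{lem-cell} now yields
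\begin{equation}\label{regular}
\E\iint_{\mathcal P}|\delta v|^2p_k\ge\tfrac14Q(v)-e^{-ck^2}.
\end{equation}

\emph{Step 3: reduction to a local estimate.} For $J=[x,x+r^2]$ and $y\in r^2\Z$, put $K=[y-r^2,y+r^2]$ and
$$(b_1,b_2,b_3,b)=r^{-1}\big(B_{x+r^2}-B_x,\ B_{y-r^2}-B_x,\ B_{y+r^2}-B_x,\ B_y-B_x\big).$$
When $K\cap J=\emptyset$, let $E_{J,y}$ be the event that these four vectors have norm at most one; otherwise let $E_{J,y}$ be empty. On this event $\iint_{J\times K}\varphi_Jp_l\ge cr$. Consequently $A_J\ge cr\sum_y\one_{E_{J,y}}$, and
\begin{equation}\label{count}
\Sigma\ge cr\,\E\sum_{J,y}\one_{E_{J,y}}|G_J|^2A_J^{-2}.
\end{equation}
The squares $J\times[y-r^2/2,y+r^2/2]$ have area $r^4$ and tile $[0,1]\times\R$. We claim that, for every regular pair $(s,s')$ in such a square,
\begin{equation}\label{local}
\E\big[\one_{E_{J,y}}|G_J|^2A_J^{-2}\,\big|\,\cF_k\big]\ge c\,r^3|V|^2p_k(s,s'),\qquad V:=\delta v(s,s').
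\end{equation}
Together with \eqref{regular} and \eqref{count}, this gives the required bound on $\Sigma$.

For the rest of the proof we condition on $\cF_k$ and fix such a pair. Regularity implies that $J$ and $K$ are disjoint, that they avoid $r_k^2\Z$, and that
\begin{equation}\label{almost-constant}
|\delta v-V|\le C4^{-n}\theta^{-1}|V|\qquad\mbox{on }J\times K.
\end{equation}

\emph{Step 4: resampling one point.} Let $G'$ and $A'$ be defined like $G_J$ and $A_J$, with $J\times K$ and $K\times J$ removed from the integrals. They do not depend on $B_y$.

The variance of a Brownian bridge is at least half the distance to the nearer endpoint. Also $\int_0^\infty(a+u)^{-3/2}\d u=2a^{-1/2}$. So the conditional density at zero of $B_u-B_{u'}$, integrated over $u\in J$ and over $u'$ in one other independent bridge of any length, is at most
\begin{equation}\label{one-bridge}
C\int_J{\rm dist}(u,\partial J)^{-1/2}\d u\le Cr.
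\end{equation}
In particular $A'\le A_J\le CA'$.

By \eqref{almost-constant} and scaling,
$$G_J=G'+r\,\Theta(b_1,b_2,b_3,b)\times V+O\big(r4^{-n}\theta^{-1}|V|\big),$$
where
$$\Theta=2\int_0^1\!\!\int_{-1}^1\varphi(\alpha)\,\E\Big[\xi\one_{\{|\xi|\le1\}}\,g_{\varsigma(\alpha,\beta)}\big(\alpha b_1+\varphi(\alpha)\xi-\bar b(\beta)\big)\Big]\d\beta\,\d\alpha.$$
Here $\varphi$ is the tent function on $[0,1]$, $\xi\sim N(0,{\rm Id}/4)$, and $\bar b$ interpolates $b_2,b,b_3$ linearly. The variance $\varsigma$ is deterministic, and $\varsigma^{-3/2}$ is integrable as in \eqref{one-bridge}. Thus $\Theta$ is a fixed continuous function.

Suppose first that $b_1=b_2=b_3=0$, so that $\bar b(\beta)=(1-|\beta|)b$. By isotropy, $\Theta$ is parallel to $b$. Pairing $\xi$ with $-\xi$ shows that $\Theta\cdot b>0$ for $b\ne0$. So for every unit vector $e$, the function $b\mapsto\Theta\times e$ is nonconstant on the unit ball. By continuity and compactness there is $c_0\in(0,1)$ such that
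$$\inf_{z\in\R^3}\int_{|b|\le1}|\Theta\times e+z|^2\,\d b\ge c\qquad\mbox{if }|e|=1\mbox{ and }|b_1|,|b_2|,|b_3|\le c_0.$$
Given the other points of level $l$, the vector $b$ is Gaussian with mean $(b_2+b_3)/2$ and covariance ${\rm Id}/2$. Let $E'\in\cF_l$ be any event that does not involve $B_y$ and on which $|b_1|,|b_2|,|b_3|\le c_0$. Integrating over $b$, and then using $A'\le A_J$ and Jensen's inequality, we obtain
\begin{equation}\label{jensen}
\aligned
\E\big[\one_{E_{J,y}}|G_J|^2A_J^{-2}\,\big|\,\cF_k\big]&\ge cr^2|V|^2\,\E\big[\one_{E'}(A')^{-2}\,\big|\,\cF_k\big]\\
&\ge cr^2|V|^2\,\frac{\P(E'\,|\,\cF_k)}{\E[A_J\,|\,E',\cF_k]^2}.
\endaligned
\end{equation}

\emph{Step 5: choice of $E'$.} By the Markov property, the conditional density of $(B_s,B_{s'})$ at $(a,a)$ is a normalized product of at most four heat kernels, with times in $[\theta r_k^2,r_k^2]$. It therefore equals
$$p_k(s,s')\,g_\tau(a-a_*),\qquad\theta r_k^2/4\le\tau\le r_k^2,$$
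where $a_*$ is a convex combination of the values of $B$ at the endpoints of $I$ and $I'$. We take
$$E'=\big\{|B_x-a_*|\le r_k,\ |b_1|,|b_2|,|b_3|\le c_0\big\}.$$
The conditional density of $(B_x,b_1,b_2,b_3)$ contains two kernels for the short increments, which are of order one on $E'$. It also contains the previous kernels with $a=B_x$, shifted by $O(r)$ in space and $O(r^2)$ in time. By tameness their spatial arguments are $O(kr_k)$. So the shifts change their logarithms by
$$O\big(k\theta^{-1}2^{-n}+k^2\theta^{-2}4^{-n}\big)=O(1).$$
On $E'$ the density is thus comparable to $p_k(s,s')g_\tau(a-a_*)$. It follows that
\begin{equation}\label{prob}
\P(E'\,|\,\cF_k)\ge cr^3p_k(s,s'),
\end{equation}
where $r^3$ is the Jacobian of the rescaled offset $b_2$; this factor is suppressed in the comparison of densities. It also follows that, given $E'$, the density of $(B_x,b_1,b_2,b_3)$ is at most $C\theta^{-3/2}r_k^{-3}$. Adding the bridge in $J$, we see that for $u\in J$ the density of $B_u$ given $E'$ and $\cF_k$ satisfies
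$$q_u(z)\le C\theta^{-3/2}r_k^{-3}e^{-|z-a_*|/r_k}\le C\theta^{-3/2}r_k^{-3}e^{-|z-B_{\inf I}|/(kr_k)}.$$

We now bound $\E[A_J\,|\,E',\cF_k]$. By the martingale property, $p_l$ may be replaced by the density at zero given $\cF_k$ and $(B_x,b_1,b_2,b_3)$. The set $J\times J$ contributes at most
$$Cr\iint_{[0,1]^2}|\alpha-\beta|^{-1/2}(1-|\alpha-\beta|)^{-3/2}\,\d\alpha\,\d\beta\le Cr.$$
The set $(I\cup I')\setminus J$ consists of at most five bridges, which contribute $Cr$ by \eqref{one-bridge}. Given $\cF_k$, the path outside $I\cup I'$ is independent of the path inside. Its contribution is at most
$$2\int_J\int_{\R\setminus(I\cup I')}\E[q_u(B_{u'})\,|\,\cF_k]\,\d u'\d u\le Cr^2\theta^{-3/2}r_k^{-1}\nu_I\le Cr\,2^{-n}\theta^{-3/2}k^4\le r.$$
Hence $\E[A_J\,|\,E',\cF_k]\le Cr$. With \eqref{jensen} and \eqref{prob}, this proves \eqref{local}.
\end{proof}

\subsection{From deformations of the chain to flows of the fluid}

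A \emph{$j$-cube} is a closed axis-parallel cube $R$ with side $4r_j$ and centre in $r_j\Z^3$. We write $aR$ for its concentric dilate. We call $R$ \emph{active} if the path $B$ meets $2R$, and we put $\cS_R=\{s\in\R:B_s\in3R\}$. The next lemma, proved in the appendix, lets us use test fields that are not divergence free.

\begin{lemma}\label{lem-pressure}
There is a random integer $\cK$ with $\P(\cK>j)\le Ce^{-cj^{4/3}}$ such that the following holds for all $j\ge\cK$. We have $\sup_{[0,1]}|B|\le j$. If $R$ is a $j$-cube centred within distance $2j$ of the origin, then:
\begin{itemize}
\item[\rm(i)] $|\cS_R|\ge j^{-2}r_j^2$ if $R$ is active;
\item[\rm(ii)] for $F\in\FC$, with $U$ as in \eqref{stokes}, and every smooth $u$ supported in $R$,
$$|\<DF,u(B)\>|\le e^{Cj^{2/3}}\,r_j^{3/2}\,\|\nabla u\|_\infty\|\nabla U\|_{L^2(2R)}.$$
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop-key}]
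Put $k_0=k$, $v_0=v$ and $k_{i+1}=k_i^+$. Let $v_{i+1}=v_i+w_i$, with $w_i$ given by Lemma \ref{lem-gain}. Then $v_i\in\cA_{k_i}$, $|v_i|\le2^i$ and $\E\<DF,v_i\>=\E\<DF,v\>$. Since $k_i\ge i$, the recursion and \eqref{Q0} give
\begin{equation}\label{decay}
Q(v_i)+4^ie^{-ck_i^2}\le C2^k(1-c_1)^i.
\end{equation}
Moreover $k_i^{9/10}\le k^{9/10}+3i$, whence
\begin{equation}\label{levels}
k_i^{2/3}\le k^{2/3}+Ci^{20/27}.
\end{equation}

Let $\rho_i=r_{k_{i+1}}$. Take a smooth partition of unity $(\chi_R)$ subordinate to the $k_{i+1}$-cubes, with $|\nabla\chi_R|\le C/\rho_i$. Let $c_R$ be the mean of $v_i$ over $\cS_R$ if $R$ is active, and $c_R=0$ otherwise. Put
$$u_i=\sum_R\chi_Rc_R,\qquad N_i=\sum_{R\ {\rm active}}\int_{\cS_R}|v_i-c_R|^2\,\d s.$$
Only cubes for which $3R$ meets $B([0,1])$ contribute to these sums. By convexity, $\|v_i-u_i(B)\|_{L^2}^2\le N_i$. On the event $H_i=\{\cK\le k_{i+1}\}$, Lemma \ref{lem-pressure}(i) gives
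$$N_i=\sum_{R\ {\rm active}}\frac1{2|\cS_R|}\iint_{\cS_R^2}|\delta v_i|^2\le Ck_i^2\rho_i\iint|\delta v_i|^2g_{\rho_i^2}(B_s-B_{s'}).$$
By \eqref{near}, \eqref{decay} and Lemma \ref{lem-gain},
\begin{equation}\label{N-bound}
\E\big[(N_i+\|w_i\|_{L^2}^2)\one_{H_i}\big]\le k_i^C\,r_{k_i}2^k(1-c_1)^i.
\end{equation}
Off $H_i$ we use $|v_i-u_i(B)|\le2^{i+1}$, the compact support of $DF$ and the tail of $\cK$. It follows that $\E\<DF,v_i-u_i(B)\>\to0$. Therefore
\begin{equation}\label{telescope}
\E\<DF,v\>=\E\<DF,u_0(B)\>+\sum_{i\ge0}\E\<DF,(u_{i+1}-u_i)(B)\>.
\end{equation}

Write $u_{i+1}-u_i=\sum\chi_R\chi_{R'}(c_{R'}-c_R)$, where $R'$ runs over the $k_{i+2}$-cubes. Only the pairs for which $R\cap R'$ meets the path contribute to \eqref{telescope}. For such a pair both cubes are active and $\cS_{R'}\subset\cS_R$, so
$$|c_{R'}-c_R|^2\le\frac2{|\cS_{R'}|}\int_{\cS_{R'}}\big(|w_i|^2+|v_i-c_R|^2\big).$$
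On $H_i$, the sum of these squares is at most $Ck_i^2\rho_{i+1}^{-2}(\|w_i\|_{L^2}^2+N_i)$. Apply Lemma \ref{lem-pressure}(ii) in each $R'$, and then the Cauchy--Schwarz inequality. The cubes $2R'$ have bounded overlap, and $r_{k_i}/\rho_{i+1}\le e^{Ck_i^{1/10}}$. So on $H_i$,
$$\<DF,(u_{i+1}-u_i)(B)\>^2\le e^{Ck_i^{2/3}}\,r_{k_i}^{-1}\big(\|w_i\|_{L^2}^2+N_i\big)\,\cM(DF).$$
In the same way, on $H_0$ we have $\sum_R|c_R|^2\le Ck^2\rho_0^{-2}\|v\|_{L^2}^2$, and hence
$$\<DF,u_0(B)\>^2\le e^{Ck^{2/3}}2^k\,\cM(DF).$$

Off $H_i$, the fields $u_i$ and $u_{i+1}$ have $C^1$ norm at most $2^{C\cK}$ and are supported within distance $\cK+1$ of the origin. Decomposing them over the $\cK$-cubes and using Lemma \ref{lem-pressure}(ii), we bound the same squares by $2^{C\cK}\cM(DF)$. Note that $\E[2^{C\cK}\one_{H_i^c}]\le Ce^{-ck_i^{4/3}}$.

Insert these bounds in \eqref{telescope} and use \eqref{N-bound}:
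$$|\E\<DF,v\>|\le C\cE_0(F)^{1/2}\sum_{i\ge0}\Big(e^{Ck_i^{2/3}}2^k(1-c_1)^i+e^{-ck_i^{4/3}}\Big)^{1/2}.$$
By \eqref{levels}, the sum is at most $Ce^{Ck^{2/3}}2^{k/2}\le C2^{3k/4}$.
\end{proof}

\section{Appendix: proofs of Lemmas \ref{lem-cell} and \ref{lem-pressure}}

The first proof rests on the convexity of the Gaussian exponent on a cell.

\begin{proof}[Proof of Lemma \ref{lem-cell}]
For (i) and (ii), rescale so that $r_k=1$ and use coordinates $(\alpha,\beta)\in[0,1]^2$. On a square, $\sigma_k^2=\alpha(1-\alpha)+\beta(1-\beta)$. On a triangle, $\sigma_k^2=\tau(1-\tau)$ with $\tau=|\alpha-\beta|$. In both cases $\sigma_k^2$ is concave, while $m_k$ and $\delta v$ are affine. Hence
$$\mathcal J=\frac{|m_k|^2}{2(\sigma_k^2+\rho^2)}$$
is convex in the interior of the cell. Let $\mathcal J_0\ge0$ be its infimum and let $m=\max_{\mathcal C}|\delta v|$. On a triangle $|\delta v|=m\tau$. Therefore
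$$|\delta v|^2p^\rho_k\le m^2e^{-\mathcal J_0}\,\omega,$$
where $\omega=\sigma_k^{-3}$ on a square and $\omega=\tau^2\sigma_k^{-3}$ on a triangle. The function $\omega$ is singular only at corners, where it grows like the distance to the power $-3/2$. So $\omega\in L^{5/4}$. This proves (i), and H\"older's inequality gives
\begin{equation}\label{cell-upper}
\iint_S|\delta v|^2p_k^\rho\le Cm^2e^{-\mathcal J_0}|S|^{1/5}.
\end{equation}

Fix a closed disc $\mathcal D$ in the interior of the cell. If the cell is tame, then $\mathcal J\le Ck^2$ on $\mathcal D$. Choose an interior point $z_0$ with $\mathcal J(z_0)\le\mathcal J_0+1$, and put $\mathcal D'=(1-k^{-2})z_0+k^{-2}\mathcal D$. On $\mathcal D'$, convexity gives $\mathcal J\le\mathcal J_0+C$, and concavity gives $\sigma_k^2\ge ck^{-2}$. Since $\rho\le k^{-2}$ and $\mathcal J_0\le Ck^2$, we have there
$$\frac{|m_k|^2}{2\sigma_k^2}=\mathcal J\Big(1+\frac{\rho^2}{\sigma_k^2}\Big)\le\mathcal J_0+C.$$
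Thus $p_k\ge ce^{-\mathcal J_0}$ on $\mathcal D'$. Since $\delta v$ is affine, $\iint_{\mathcal D'}|\delta v|^2\ge ck^{-8}m^2$. Comparison with \eqref{cell-upper} proves (ii).

For (iii), return to the original scale. Weighting by $p_k^\rho(s,s')/\E p_k^\rho(s,s')$ gives, on $\cF_k$, the law of $B$ conditioned on $B_s-B_{s'}+\rho\zeta=0$, where $\zeta$ is an independent standard Gaussian vector. Under this law, the difference of any two endpoint values is a sum of at most two increments over times at most $r_k^2$, and possibly $\pm\rho\zeta$. It is a centred Gaussian vector with variance at most $Cr_k^2$, since conditioning does not increase variances. So the cell fails to be tame with probability at most $Ce^{-ck^2}$. Integrate as in \eqref{Q0}.
\end{proof}

For the second proof we show that the fluid around the chain is well connected.

\begin{proof}[Proof of Lemma \ref{lem-pressure}]
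We take $j$ large and put $\lambda=\lceil j^{2/3}\rceil$. Divide a $j$-cube $R$ into equal small cubes, $4^\lambda$ along each side. Let $\rho$ be their side, and call their centres \emph{sites}. A site is \emph{free} if its distance from the path exceeds $3\rho$. We call $R$ \emph{open} if some nearest-neighbour connected set of free sites contains more than $99\%$ of its sites.

\emph{Step 1: $R$ fails to be open with probability at most $Ce^{-c\lambda^2}$.} Use $\rho$ as the unit of length. Partition the sites into the connected components of free sites and the non-free singletons. If $R$ is not open, some union $A$ of these pieces has density in $[0.01,0.99]$.

There are nested boxes of sites $\Lambda_0\supset\dots\supset\Lambda_\lambda$, of sides $n_i=2^{-i}4^\lambda$, in each of which $A$ has density in $[0.005,0.995]$. Indeed, the density in $\Lambda_{i-1}$ is the mean of the densities in its eight dyadic sub-boxes. Moving a sub-box by one step changes its density by at most $1/n_i$. So $\Lambda_i$ can be chosen with density within $1/n_i$ of that in $\Lambda_{i-1}$, and $\sum_i1/n_i\le2^{1-\lambda}$.

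Apply the Efron--Stein inequality to $\one_A$ as a function of the three coordinates in $\Lambda_i$. It shows that at least $cn_i^2$ axis-parallel lattice lines meet both $A\cap\Lambda_i$ and $\Lambda_i\setminus A$. Each such line contains a non-free site of $\Lambda_i$.

Fix a small constant $c_2>0$. For a site $x$, consider the axis-parallel lattice lines at distance at least $c_2n_i$ from $x$, and intersect them with $x+[-n_i,n_i]^3$. Let $\mathfrak T_i$ be the family of closed $3$-neighbourhoods of the resulting segments, which we call tubes. For $T\in\mathfrak T_i$ put $\omega_T=n_i^{-2}$ and $h_T=n_i^{-1/2}$, and let
$$N=\sum_{i=0}^\lambda\sum_{T\in\mathfrak T_i}\omega_T\one_{\{B\ {\rm hits}\ T\}}.$$
We have discarded at most $Cc_2^2n_i^2$ lines at scale $i$. So if $R$ is not open, then $N\ge c\lambda$ for some site $x$, namely for any $x\in\Lambda_\lambda$. There are only $64^\lambda$ sites. It is therefore enough to bound $\P(N\ge c\lambda)$ for a fixed $x$ and a one-sided Brownian motion.

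The function $V_T(z)=\int\min(1,|z-z'|^{-1})\,\d z'$, integrated along the axis of $T$, is positive and superharmonic. It is at least $c\log n_i\ge c\lambda$ on $T$. Hence $\P_z(\mbox{hit }T)\le CV_T(z)/\lambda$, and
$$\sum_{T\in\mathfrak T_i}\omega_T\P_z(\mbox{hit }T)\le\frac C\lambda\min\Big(1,\frac{n_i}{|z-x|}\Big).$$
Summing over the scales, we find for $z$ in any tube $T$ that
$$\sum_{T'}\omega_{T'}h_{T'}\P_z(\mbox{hit }T')\le\frac C\lambda|z-x|^{-1/2}\le\frac C\lambda h_T.$$
We now use Kac's moment method. Expand $N^q$ and order the $q$ tubes by their hitting times. Insert $1\le2^\lambda h_T$ for the last tube, and apply the strong Markov property $q-1$ times. Since $\sum_T\omega_Th_T\le C$, this gives
$$\E N^q\le C\,q!\,2^\lambda(C/\lambda)^{q-1}.$$
Thus $\E e^{c\lambda N}\le C\lambda2^\lambda$, and Markov's inequality completes Step 1.

\emph{Step 2: definition of $\cK$.} Call $j$ good if $\sup_{[0,1]}|B|\le j$ and every $j$-cube $R$ centred within distance $3j$ of the origin has the following properties: it is open, $|\cS_R|\le j^2r_j^2$, and $|\cS_R|\ge j^{-2}r_j^2$ if it is active.

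For one cube, the upper bound on $|\cS_R|$ fails with probability at most $Ce^{-cj^2}$, by Khasminskii's lemma. So does the lower bound, by the strong Markov property at the hitting time of $2R$, applied to each half of the path. There are at most $e^{Cj}$ cubes. With Step 1, we see that $j$ fails to be good with probability at most $Ce^{-cj^{4/3}}$. Let $\cK$ be the least integer above a large constant such that all $j\ge\cK$ are good. Only (ii) remains to be proved.

\emph{Step 3: the pressure.} Off the path, $\nabla\mathsf p=\Delta U$ is harmonic. Let $x$ be a free site and let $\mathsf B(x,a)$ denote a ball. The mean value property and one integration by parts give
$${\rm osc}_{\mathsf B(x,2\rho)}\,\mathsf p\le C\rho^{-3/2}\|\nabla U\|_{L^2(\mathsf B(x,3\rho))}.$$
Chain these estimates along the large component of an open $j$-cube $R$. We obtain a number $\mathsf p_R$ such that
$$|\mathsf p-\mathsf p_R|\le d_R:=e^{Cj^{2/3}}r_j^{-3/2}\|\nabla U\|_{L^2(2R)}$$
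on $99\%$ of the volume of $R$, and on all of $R$ if $R$ is not active.

Each $j$-cube splits into eight $(j+1)$-cubes, its children. If $R$ and a child $R'$ are open, their two sets of $99\%$ volume intersect. Therefore $|\mathsf p_R-\mathsf p_{R'}|\le d_R+d_{R'}\le Cd_R$.

Now let $R$ be as in the lemma. All its descendants have the properties in Step 2. For almost every point of $R$, follow the descendants containing it down to the first inactive one. This gives
$$\int_R|\mathsf p-\mathsf p_R|\le|R|\,d_R+C\sum_{R'}|R'|\,d_{R'},$$
where $R'$ runs over the active descendants, including $R$ itself. At level $j'$, the sets $\cS_{R'}\subset\cS_R$ have bounded overlap, so there are at most $Cj'^4\,4^{j'-j}$ active descendants. The cubes $2R'\subset2R$ also have bounded overlap. By the Cauchy--Schwarz inequality,
$$\aligned
\int_R|\mathsf p-\mathsf p_R|&\le C\sum_{j'\ge j}e^{Cj'^{2/3}}\,r_{j'}^{3/2}\,j'^2\,2^{j'-j}\,\|\nabla U\|_{L^2(2R)}\\
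&\le e^{Cj^{2/3}}r_j^{3/2}\|\nabla U\|_{L^2(2R)},
\endaligned$$
because $r_{j'}^{3/2}2^{j'-j}=r_j^{3/2}2^{-(j'-j)/2}$. Since $\int\div u=0$, we may replace $\mathsf p$ by $\mathsf p-\mathsf p_R$ in \eqref{stokes}, and (ii) follows.
\end{proof}

\end{document}
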